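\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\sD}{\mathsf D}
\newcommand{\bD}{\mathbf D}
\newcommand{\vr}{\varrho}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Separatrix splitting under fast quasi-periodic forcing\\ with finitely many harmonics}
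\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a pendulum driven by a trigonometric polynomial in $d\ge2$ angles with frequencies
$\omega/h$. The amplitude is fixed or is a power of $h$. First-order perturbation theory predicts
a splitting of the separatrices of order $e^{-c/h}$. Since the work of Sim\'o (1994) it has been
expected that harmonics of high order produce a much larger splitting, but a matching lower bound
has been missing. We prove one for badly approximable $\omega$ and a forcing with nonnegative
Fourier coefficients. Up to a shift of the angles, this includes every sum of $d$ harmonic
oscillations. For all small $h$ the splitting is $\exp[-(1+o(1))E_1]$, where $E_1$ is the first
minimum of an explicit function on $\ZZ^d$ and has order $h^{-1/d}(\log 1/h)^{1-1/d}$. The
symmetric homoclinic orbit is transversal for all small $h$, and the successive minima of the same
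function give the sizes of all eigenvalues of the splitting matrix. The proof carries a positivity
argument of Gulkanov from one fast frequency to several, and from the inner equation to orders of
perturbation theory that grow as $h\to0$.
\end{abstract}

\section{Introduction}

This paper concerns the size of the separatrix splitting for a pendulum under a quasi-periodic
forcing all of whose frequencies are fast. The known asymptotic formulas~\cite{DGJS97,DG04,DGG16,DGG20}
assume that the forcing has infinitely many harmonics and that the nearly resonant ones are as
large as analyticity allows. The Melnikov integral then gives the answer. For the simplest forcing,
such as $\cos\theta_1+\cos\theta_2$, these harmonics are absent. They are created only at very high
orders of perturbation theory~\cite{Simo94,SV01}, and a lower bound requires showing that the many
terms of such an order do not cancel. We show that they have a common sign. This determines the
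exponent of the splitting (Theorem~\ref{thm:size}) and proves transversality
(Theorem~\ref{thm:matrix}). For the golden mean the exponents are elementary functions of the
small parameter (Theorem~\ref{thm:golden}).

\subsection{The problem}

Let $d\ge2$ and $\TT=\RR/2\pi\ZZ$. The system has the Hamiltonian
\begin{equation}\label{eq:H}
H=\Omega\cdot A+\tfrac12p^2+K(\theta)(\cos q-1),\qquad K=1+\mu M,\qquad \Omega=\omega/h,
\end{equation}
where $(A,\theta)\in\RR^d\times\TT^d$. The pendulum obeys $\ddot q=K(\theta+\Omega t)\sin q$. We
make three assumptions.

\begin{itemize}
\item[(H1)] $M(\theta)=\sum_{m\in\cN}M_me^{im\cdot\theta}$, where $\cN=-\cN$ is a finite subset of
$\ZZ^d\setminus\{0\}$ that generates $\ZZ^d$, and $M_m=M_{-m}>0$.
\end{itemize}
We write $|n|$ for the smallest number of elements of $\cN$, repetitions allowed, with sum
$n\in\ZZ^d$. This length is subadditive and comparable with the Euclidean norm.
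\begin{itemize}
\item[(H2)] The vector $\omega$ is badly approximable: $|n\cdot\omega|\ge\gamma|n|^{1-d}$ for some
$\gamma>0$ and all $n\ne0$.
\item[(H3)] $h^P\le\mu\le P$, where $P\ge1$ is an arbitrary fixed number.
\end{itemize}
A shift of the angles brings any forcing $\sum_{j=1}^da_j\cos(\theta_j+\vartheta_j)$ with
$a_j\ne0$ to the form (H1), and then $|n|=\sum|n_j|$. Assumption (H2) holds, for instance, if the
components of $\omega$ form a basis of a real number field of degree $d$.

The torus $\{q=p=0,\ A=0\}$ is invariant. For small $h$ the branches of its unstable and stable
manifolds that follow the upper separatrix cut the section $q=\pi$ along graphs
$(p^u,A^u)(\theta)$ and $(p^s,A^s)(\theta)$; see Section~\ref{ss:manifolds}. Since $M$ is even, the
graphs meet at $\theta=0$. The \emph{splitting function} and the \emph{splitting matrix} are
\[
\cS(\theta)=p^u(\theta)-p^s(\theta),\qquad \bD=\partial_\theta(A^u-A^s)\big|_{\theta=0}.
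\]
The matrix is symmetric. It is invertible exactly when the homoclinic orbit with $\theta=0$ is
transversal in its energy level. The problem is to find the sizes of $\cS$ and $\bD$ as $h\to0$.

\subsection{Main results}

\paragraph{Notation.} Put
\begin{equation}\label{eq:E}
\vr=\log\frac1h,\qquad \ell=\log\frac1{\mu h^2\vr^2},\qquad \lambda_n=n\cdot\Omega,\qquad
E(n)=\frac\pi2|\lambda_n|+\ell|n| .
\end{equation}
Let $E_j$ be the least $r$ for which $\{n\in\ZZ^d:E(n)\le r\}$ contains $j$ linearly independent
vectors. We show in Lemma~\ref{lem:arith} that
\begin{equation}\label{eq:order}
E_1\asymp\dots\asymp E_d\asymp h^{-1/d}\vr^{1-1/d}.
\end{equation}
Throughout, $h$ is small, and $c$, $C$ are positive constants that may change from line to line.
They, the threshold for $h$ and the symbols $O$, $o$, $\asymp$ depend only on $M$, $\omega$, $P$.

\begin{mainthm}[size of the splitting]\label{thm:size}
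Under \textup{(H1)--(H3)},
\[
\max_\theta|\cS(\theta)|=\exp\bigl[-E_1\bigl(1+O(1/\vr)\bigr)\bigr].
\]
\end{mainthm}

\begin{mainthm}[transversality]\label{thm:matrix}
Under \textup{(H1)--(H3)}, the matrix $-\bD$ is positive definite for all small $h$. Its
eigenvalues, in decreasing order, are
\[
\exp\bigl[-E_j\bigl(1+O(1/\vr)\bigr)\bigr],\qquad j=1,\dots,d .
\]
\end{mainthm}

No values of $h$ or $\mu$ are excluded, and $\mu$ need not be small.

\begin{mainthm}[the golden mean]\label{thm:golden}
Let $M=\cos\theta_1+\cos\theta_2$ and $\omega=(1,\phi)$ with $\phi=(1+\sqrt5)/2$, and assume
\textup{(H3)}. Let $y\in[0,\frac12]$ be the distance to $\ZZ$ of the number
\[
x=\frac1{2\log\phi}\,\log\frac{\pi\sqrt5}{2\phi^2h\ell},\qquad\text{and let}\qquad
E_*=\phi\,\sqrt{\frac{2\pi\ell}{\sqrt5\,h}} .
\]
Then
\begin{align*}
\log\max|\cS|&=-E_*\cosh(y\log\phi)\,\bigl(1+O(1/\vr)\bigr),\\
\log\det\bD&=-E_*\bigl[\cosh(y\log\phi)+\cosh((1-y)\log\phi)\bigr]\bigl(1+O(1/\vr)\bigr).
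\end{align*}
\end{mainthm}

\subsection{First-order theory and the ideas of the proof}

The Melnikov potential of~\eqref{eq:H} is
$\mu\sum_{m\in\cN}M_m\,2\pi\lambda_m\,e^{im\cdot\theta}/\sinh(\pi\lambda_m/2)=O(e^{-c/h})$. By
Theorem~\ref{thm:size} it gives the wrong power of $h$ in the exponent. The two terms of $E(n)$
explain why. A harmonic $n$ first occurs at order $|n|$ in $\mu$, at a cost of about $e^{-\ell}$
per order. Integration along the separatrix then contributes $e^{-\pi|\lambda_n|/2}$. The
cheapest harmonics occur at orders comparable with $(h\vr)^{-1/d}$.

The idea for the lower bound comes from Gulkanov~\cite[Theorem~4(3)]{Gulkanov26}, who treats one
fast frequency. He writes the inner equation as an equation of second order, so that its Borel
transform is generated by convolutions and by factors that are squares. If the forcing has
nonnegative Fourier coefficients, every term is then nonnegative between the origin and the first
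frequency.

Two obstacles arise with several frequencies. The first is that the numbers $\lambda_n$ are dense,
so no interval is free of them. We replace the gap in the frequencies by a minimality property. If
$k$ is a harmonic that matters, then $E(n)+E(k-n)$ is well above $E(k)$ for every $n\ne0,k$. Hence
the intermediate frequencies \emph{in the terms that matter} stay away from the interval between
$0$ and $\lambda_k$.

The second obstacle is that the order tends to infinity. The error of the inner approximation
accumulates over the factors of a term, so we must keep the exact factors, and their transforms
change sign. We write each squared divisor as an average of shifts of the imaginary time. For each
choice of shifts the remaining integral has a real saddle point, and it is therefore positive.

\subsection{Relation to known results}

\paragraph{Upper bounds.} Bounds of the form $\exp(-ch^{-1/d})$ for analytic perturbations follow
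from averaging~\cite{Simo94} and from the Hamilton--Jacobi method~\cite{Sauzin01,LMS03}. For small
amplitudes the latter method also evaluates the harmonics that are present in the forcing. For a
trigonometric polynomial these are of order $e^{-c/h}$. Expansions of the splitting over trees are
studied in~\cite{Gallavotti94,Stenlund10}, where they serve for upper bounds. The question of lower
bounds is discussed in~\cite{Lochak99,LMS03}.

\paragraph{Infinitely many harmonics.} Delshams, Gelfreich, Jorba and Seara~\cite{DGJS97} found the
asymptotics for the model~\eqref{eq:H} with the golden mean. They take $\mu$ to be a sufficiently
high power of $h$ and assume a lower bound on the Fibonacci coefficients of $M$. Transversality
under assumptions of this kind is proved in~\cite{DG04,DGG16}, and the maximal splitting for three
cubic frequencies is found in~\cite{DGG20}. All these assumptions exclude trigonometric polynomials.

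\paragraph{Finitely many harmonics.} The closest earlier works are those of Sim\'o~\cite{Simo94}
and of Sim\'o and Valls~\cite{SV01}, the second for Arnold's example. They compare numerical values
of the splitting with Melnikov integrals taken after averaging steps, whose number in~\cite{SV01}
depends on the harmonic. The picture that Theorem~\ref{thm:size} confirms is theirs; their
arguments for it are formal and numerical. For one frequency, a leading harmonic created at a fixed
higher order is treated rigorously in~\cite{BMS24}.

\paragraph{Tools.} Before~\cite{Gulkanov26}, positivity was used for splitting constants of maps
in~\cite{Suris94,GS01}, and in the presence of small divisors for the semistandard map
in~\cite{Davie94}. Lemma~\ref{lem:count} is a form of the counting argument of Siegel and
Bryuno~\cite{Siegel42,Bryuno71}, written for trees as in~\cite{Eliasson96,Gallavotti94}. The
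reduced action of Section~\ref{sec:reduced}, and its comparison with the action of two glued
half-orbits, follow Berti and Bolle~\cite{BB02}.

\paragraph{What is new.} We know of no earlier lower bound of the correct exponential order for a
trigonometric polynomial with several fast frequencies and an amplitude that is not exponentially
small. The new steps are the notion of an irreducible harmonic, the reduction of
Section~\ref{sec:slow}, which keeps the sharp exponent of every harmonic, and the positivity proof
of Section~\ref{sec:positive}. The proofs do not depend on any of the papers cited.

\subsection{Structure of the paper}

Section~\ref{sec:reduced} states two propositions on a reduced action and derives the theorems from
them. Section~\ref{sec:prelim} sets up the function spaces, and Section~\ref{sec:outline} outlines
the rest. The first proposition is proved in Sections~\ref{sec:fast} and~\ref{sec:slow}, the second
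in Sections~\ref{sec:trees} and~\ref{sec:positive}. Section~\ref{sec:discussion} lists open
questions.

\section{The reduced problem}\label{sec:reduced}

\subsection{Irreducible harmonics}

By (H3), $\ell\asymp\vr$. The function $E$ is even and subadditive.

\begin{lemma}\label{lem:arith}
Relation~\eqref{eq:order} holds. If $k\ne0$ and $E(k)\le2E_d$, then $|\lambda_k|\asymp E_1$ and
$|k|\asymp E_1/\vr$.
\end{lemma}

\begin{proof}
By (H2), $E(n)\ge\gamma h^{-1}|n|^{1-d}+\ell|n|\ge c(\ell^{d-1}/h)^{1/d}$ for $n\ne0$. The function
$E$ is comparable with a norm whose unit ball has volume of order $h\ell^{1-d}$. Minkowski's second
theorem gives $E_1\cdots E_d\le C\ell^{d-1}/h$, and~\eqref{eq:order} follows. If $E(k)\le2E_d$,
then $|\lambda_k|\le CE_1$ and $|k|\le CE_1/\vr$. The reverse bounds follow from
$|\lambda_k||k|^{d-1}\ge\gamma/h\ge cE_1(E_1/\vr)^{d-1}$.
\end{proof}

In particular, a factor $h^{\pm C}$ is $e^{o(E_1/\vr)}$ and never affects the theorems. We put
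$\kappa=\vr^{-1/3}$ and note that
\begin{equation}\label{eq:sum}
\sum_{n\ne0}e^{-\kappa E(n)}\le e^{-\kappa E_1/2}\sum_{n\neq0}e^{-\kappa\ell|n|/2}\le h^2 .
\end{equation}

\begin{definition}
A vector $k\ne0$ is \emph{irreducible} if $E(k)\le2E_d$ and
\begin{equation}\label{eq:gap}
E(n)+E(k-n)\ge E(k)+\tfrac12E_1\qquad\text{for all }n\ne0,k .
\end{equation}
\end{definition}

\begin{lemma}\label{lem:decomp}
If $k\ne0$ is not irreducible and $E(k)\le2E_d$, then $k$ is a sum of at most $C$ irreducible
vectors $n_i$ with $E(n_i)\le E(k)-\frac12E_1$.
\end{lemma}

\begin{proof}
If~\eqref{eq:gap} fails for $n$, then $E(n)$ and $E(k-n)$ are both less than $E(k)-\frac12E_1$.
Repeat with each part that is not irreducible. This stops after at most $4E_d/E_1$ rounds.
\end{proof}

\subsection{The manifolds and the reduced action}\label{ss:manifolds}

Let $q^0(t)=4\arctan e^t$ and $\psi=\dot q^0=2/\cosh t$. Then $\sin q^0=\dot\psi$,
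$1-\cos q^0=\psi^2/2$ and $\int\psi^2=8$. On $q^0+H^1(\RR)$ consider the action
\[
\cI_\theta(q)=\int_\RR\bigl[\tfrac12\dot q^2+K(\theta+\Omega t)(1-\cos q)\bigr]dt,
\]
and let $\cI^0$ be the action for $\mu=0$. Choose a trigonometric polynomial $\tilde M$ with
$\omega\cdot\partial\tilde M=M$. Then
$\cI_\theta-\cI^0=-\mu h\int\tilde M(\theta+\Omega t)\,\dot q\sin q\,dt$, which is $O(h)$ in $C^2$
on bounded sets.

The second variation of $\cI^0$ at $q^0$ is given by the operator $-\partial_t^2+\cos q^0$, with
spectrum $\{0\}\cup[1,\infty)$ and kernel $\RR\psi$. Since $\psi(0)\ne0$, it is coercive on the
functions that vanish at $t=0$. Hence $\cI_\theta$ is uniformly convex on a ball of fixed radius
about $q^0$ in the set $\{q(0)=\pi\}$. It has exactly one critical point $q^*_\theta=q^0+O(h)$
there, which depends smoothly on $\theta$.

The restrictions of $q^*_\theta$ to $t\le0$ and $t\ge0$ are the orbits on the unstable and stable
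manifolds, and $p^{u}$, $p^s$ are their velocities at $t=0$. Put
$L(\theta)=\cI_\theta(q^*_\theta)$. This function is even, and
\begin{equation}\label{eq:L}
\cI_\theta'(q^*_\theta)y=\cS(\theta)\,y(0),\qquad
\partial L=\int\partial K\,(1-\cos q^*_\theta)\,dt=A^u-A^s,\qquad \bD=\partial^2L(0).
\end{equation}

We compute with a different family of curves, which have no corner.

\begin{proposition}[reduction]\label{prop:reduction}
There are real functions $q_\beta\in q^0+H^2(\RR)$ and $\alpha(\beta)$, smooth in
$\beta\in\TT^d$, with the following properties.
\begin{enumerate}
\item $\ddot q_\beta=K(\beta+\Omega t)\sin q_\beta+\alpha(\beta)\psi$ and
$q_{-\beta}(-t)=2\pi-q_\beta(t)$.
\item In $L^2\cap L^\infty$ the functions $q_\beta-q^0$, $\dot q_\beta-\psi$ and
$\Omega\cdot\partial_\beta q_\beta$ are $o(1)$, and $\partial_\beta q_\beta$ is $O(1)$.
\item The Fourier coefficients of the even function $\cA(\beta)=\cI_\beta(q_\beta)$ satisfy
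$|\cA_n|\le e^{-(1-4\kappa)E(n)}$ for $n\ne0$.
\end{enumerate}
\end{proposition}

\begin{proposition}[positivity]\label{prop:positive}
If $k$ is irreducible, then $\cA_k>0$ and $\cA_k=e^{-E(k)+O(|k|)}$.
\end{proposition}

\subsection{Deduction of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
The curve $q_\beta$ takes the value $\pi$ at a unique time $t_\beta=o(1)$. Put
$\Psi(\beta)=\beta+\Omega t_\beta$. This map of $\TT^d$ is homotopic to the identity, hence onto.
Let $\theta=\Psi(\beta)$ and $\hat q=q_\beta(\cdot+t_\beta)$. Then $\hat q(0)=\pi$,
$\cI_\theta(\hat q)=\cA(\beta)$ and $\cI'_\theta(\hat q)y=-\alpha\int\psi(t+t_\beta)\,y\,dt$.
Uniform convexity gives
\begin{equation}\label{eq:compare}
\|\hat q-q^*_\theta\|_{H^1}\le C|\alpha|,\qquad 0\le\cA(\beta)-L(\Psi(\beta))\le C\alpha^2 .
\end{equation}
On the segment from $\hat q$ to $q_\theta^*$ the functional $\cI_\theta''[\,\cdot\,,\psi]$ is
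$o(1)$, because $\psi$ is in the kernel of the unperturbed second variation. Therefore
$\cI_\theta'(q_\theta^*)\psi-\cI_\theta'(\hat q)\psi=o(1)\alpha$. By~\eqref{eq:L} this reads
$2\cS(\theta)=-(8+o(1))\alpha$.

Next, integrating the term with $\Omega\cdot\partial K$ by parts, we find
\begin{equation}\label{eq:alpha}
\Omega\cdot\partial\cA=\alpha\int\psi\,(\dot q_\beta-\Omega\cdot\partial_\beta q_\beta)\,dt
=(8+o(1))\,\alpha .
\end{equation}
Thus $\max|\cS|\asymp\max|\Omega\cdot\partial\cA|$. The last number lies between
$\max_n|\lambda_n\cA_n|$ and $\sum_n|\lambda_n\cA_n|$. Every $n\ne0$ with $E(n)\le\frac32E_1$ is
irreducible, and there are at most $h^{-C}$ of them. Apply Proposition~\ref{prop:positive} to these
vectors, and Proposition~\ref{prop:reduction}(3) with~\eqref{eq:sum} to the others.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matrix}]
Consider the quadratic form $\mathbf H[x]=-\partial^2\cA(0)[x]=\sum_n\cA_n(n\cdot x)^2$. Let
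$\mathbf H_0$ be the part of the sum taken over irreducible $n$.

\emph{The eigenvalues of $\mathbf H_0$.} The vectors with $E(n)<E_j$ span a space of dimension less
than $j$. On its orthogonal complement, $\mathbf H_0[x]\le e^{-E_j+CE_1/\vr}\|x\|^2$. By
Lemma~\ref{lem:decomp} there are $j$ independent irreducible vectors with $E(n)\le E_j$. Their Gram
matrix has integer entries of size at most $h^{-C}$, so its least eigenvalue is at least $h^{C}$.
All terms of $\mathbf H_0$ are nonnegative, and so $\mathbf H_0[x]\ge e^{-E_j-CE_1/\vr}\|x\|^2$ on
the span of these vectors. By the minimax principle the $j$th eigenvalue of $\mathbf H_0$ is
$e^{-E_j+O(E_1/\vr)}$.

\emph{The other harmonics.} Those with $E(n)>2E_d$ contribute at most $e^{-3E_d/2}\|x\|^2$. If
$E(n)\le2E_d$ and $n$ is not irreducible, Lemma~\ref{lem:decomp} gives
\[
|\cA_n|(n\cdot x)^2\le Ce^{-E_1/3}\sum_i\cA_{n_i}(n_i\cdot x)^2\le Ce^{-E_1/3}\,\mathbf H_0[x].
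\]
Hence $\mathbf H[x]=(1+o(1))\mathbf H_0[x]$ uniformly in $x$.

\emph{Passage to $\bD$.} By symmetry $\Psi(0)=0$ and $\partial\cA(0)=\partial L(0)=0$. By
\eqref{eq:compare} and~\eqref{eq:alpha}, the Hessian of $\cA-L\circ\Psi$ at zero, evaluated on $x$,
lies between $0$ and
\[
C\,\mathbf H(\Omega,x)^2\le C\,\mathbf H[\Omega]\,\mathbf H[x]=o(1)\,\mathbf H[x].
\]
So $-\bD[\Psi'(0)x]=(1+o(1))\mathbf H[x]$. Finally, $\Psi'=\mathrm{Id}+\Omega\otimes\partial t_\beta$,
where $\partial t_\beta=O(1)$ and $\Omega\cdot\partial t_\beta=o(1)$ by
Proposition~\ref{prop:reduction}(2). Thus $\Psi'(0)$ and its inverse have norms $O(1/h)$, and the
minimax principle completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:golden}]
Put $\nu(k)=|k_1^2+k_1k_2-k_2^2|=|k\cdot\omega|\,|k_1-k_2/\phi|$. If $E(k)\le2E_2$, then
$k\cdot\omega=o(1)$ and $|k|\,|k\cdot\omega|=(1+o(1))\phi^2\nu(k)/\sqrt5$. It follows that
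$E(k)\ge(1+o(1))E_*\sqrt{\nu(k)}$.

Among these vectors, those with $\nu(k)=1$ are $\pm(f_{j+1},-f_j)$, where $f_j$ are the Fibonacci
numbers. For them $|k\cdot\omega|=\phi^{-j}$ and $|k|=f_{j+2}=\phi^{j+2}/\sqrt5+o(1)$, whence
$E(k)=E_*\cosh((j-x)\log\phi)+o(\ell)$. Since $\cosh\log\phi<\sqrt2$, the two minima come from the
two integers $j$ nearest to $x$, up to an error $o(\ell)$. Now apply Theorems~\ref{thm:size}
and~\ref{thm:matrix}.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

\subsection{Function spaces}

Put $\eta=\vr^{-2}$ and $a=\frac\pi2-\eta$. For $f(u)=\int e^{i\sigma u}\,d\hat f(\sigma)$ let
$[f]=\int e^{a|\sigma|}\,|d\hat f|$. Let $\cX$ be the Banach space of those $f$ for which $\hat f$
has a density and
\[
\|f\|=[f]+\operatorname*{ess\,sup}_\sigma e^{a|\sigma|}|\hat f(\sigma)|<\infty .
\]
On each horizontal line of the strip $|\Im u|\le a$, the $L^2$ and $L^\infty$ norms of $f$ are at
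most $C\|f\|$. We have $[fg]\le[f][g]$ and $\|fg\|\le[f]\,\|g\|$. For $f,g\in\cX$ and real $\lambda$,
\begin{equation}\label{eq:pair}
\Bigl|\int_\RR fg\,e^{i\lambda u}\,du\Bigr|\le2\pi e^{-a|\lambda|}\|f\|\,\|g\| .
\end{equation}
The transforms of $\psi$, $\sin q^0$ and $1-\cos q^0$ are
\begin{equation}\label{eq:transforms}
\frac1{\cosh(\pi\sigma/2)},\qquad\frac{i\sigma}{\cosh(\pi\sigma/2)},\qquad
\frac{\sigma}{\sinh(\pi\sigma/2)},
\end{equation}
so the norms of these three functions are at most $\vr^C$.

For $f(u,\theta)=\sum f_n(u)e^{in\cdot\theta}$ we write
\[
\|f\|_*=\sum_n\|f_n\|,\qquad \sD=\partial_u+\Omega\cdot\partial_\theta,\qquad
\cM_nf=\int_\RR f_n(u)e^{i\lambda_nu}\,du .
\]
We apply $\cM_n$ only to sums of products of two functions with coefficients in $\cX$. Integration
by parts gives $\cM_n\sD f=0$ and $\cM_n\partial_uf=-i\lambda_n\cM_nf$.

\subsection{The linearized pendulum}

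\begin{lemma}\label{lem:green}
For $r\in\cX$ there is a unique pair $(b,\alpha)\in H^2\times\mathbb C$ with
$b''-b\cos q^0=r+\alpha\psi$ and $\int b\psi=0$. It satisfies
$\|b\|+\|b'\|+\|b''\|\le\vr^C\|r\|$.
\end{lemma}

\begin{proof}
On the real line, $\alpha=-\frac18\int r\psi$ and $\|b\|_{H^2}\le C\|r\|$. The equation continues
$b$ to the strip $|\Im u|<a$. There $|\cos q^0|\le C\Delta^{-2}$ with $\Delta=\frac\pi2-|\Im u|$.
Gronwall's inequality for $|b|/\Delta+|b'|$ along vertical segments loses only a factor
$\Delta^{-C}$. Hence the $L^2$ norms of $b$ on horizontal lines are at most $\vr^C\|r\|$, and so is
the $L^2$ norm of $e^{a|\sigma|}\hat b$.

Now $(1+\sigma^2)\hat b$ is the transform of $\frac12\psi^2b-r-\alpha\psi$. By the Cauchy--Schwarz
inequality it is at most $\vr^C\|r\|e^{-a|\sigma|}$. This bounds $\|b\|$. The equation then bounds
$\|b''\|$, and $\|b'\|\le\|b\|+\|b''\|$.
\end{proof}

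\section{Outline of the proof}\label{sec:outline}

We look for $q_\beta(t)=Q(t,\beta+\Omega t)$, where $Q(u,\theta)=\bar q(u)+W(u,\theta)$ and
$\bar q=q^0+b$. The operator $\sD$ multiplies $e^{i\sigma u+in\cdot\theta}$ by
$i(\sigma+\lambda_n)$. The \emph{fast part} $W$ balances the components of the force $K\sin Q$ with
$n\ne0$ on which this divisor is not too small. It is a convergent sum over trees.

The remaining components drive the \emph{slow part} $b$. They depend on $\beta$ only through the
numbers $z_n=e^{in\cdot\beta}$. We treat the $z_n$ as independent complex variables and find that
they may be almost as large as $e^{E(n)}$. Cauchy's inequalities then give
Proposition~\ref{prop:reduction}. They also show that an irreducible coefficient $\cA_k$ is, up to a
small error, the coefficient of $z_k$. We express the latter through trees in which the harmonic
$k$ appears only at the root, and prove that the significant trees are positive.

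\begin{center}
\begin{tabular}{lll}
\toprule
Step & Statement & Uses\\
\midrule
Small divisors of a tree & Lemma~\ref{lem:count} & (H2)\\
The fast part & Lemma~\ref{lem:fast} & Lemma~\ref{lem:count}\\
The slow part, upper bounds & Proposition~\ref{prop:reduction} & Lemmas~\ref{lem:green}, \ref{lem:fast}\\
Formula for an irreducible harmonic & Lemma~\ref{lem:formula} & \eqref{eq:gap}, Lemmas~\ref{lem:fast}, \ref{lem:linear}\\
Sign and size of one tree & Lemma~\ref{lem:tree} & \eqref{eq:gap}, Lemmas~\ref{lem:count}, \ref{lem:saddle}\\
Sum over trees & Proposition~\ref{prop:positive} & $M_m>0$, Lemmas~\ref{lem:formula}, \ref{lem:tree}\\
\bottomrule
\end{tabular}
\end{center}

\section{The fast part}\label{sec:fast}

\subsection{Trees}

For $n\ne0$ let $\Lambda_n=\eta\max\{|\lambda_n|,h^{-1/d}\}$, and define Fourier multipliers in $u$
by
\[
\chi_n(\sigma)=\mathbf 1_{\{|\sigma+\lambda_n|<\Lambda_n\}},\qquad
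g_n(\sigma)=-\frac{1-\chi_n(\sigma)}{(\sigma+\lambda_n)^2}.
\]
Given $b\in\cX$ with $\|b\|\le1$ and $\bar q=q^0+b$, we solve
\begin{equation}\label{eq:fast}
F=K\sin(\bar q+W),\qquad W_0=0,\qquad W_n=g_nF_n\quad(n\ne0).
\end{equation}

A \emph{tree} $T$ is a finite planar rooted tree with a mode $m_v\in\cN\cup\{0\}$ at each vertex
$v$. Each vertex other than the root is joined to its parent by a \emph{line} $l$. The momentum
$n_l$ is the sum of the modes over the subtree that hangs from $l$, and we require $n_l\ne0$. We
abbreviate $\lambda_{n_l}$ to $\lambda_l$. Let $N$ be the number of vertices, $n(T)$ the sum of all
modes and $c_v$ the number of children of $v$. Put
\[
w_T=\prod_v\frac{K_{m_v}}{c_v!}>0,\qquad K_0=1,\quad K_m=\mu M_m .
\]
Define $F_T$ recursively. If the root has mode $m$ and carries the subtrees $T_1,\dots,T_j$, then
\[
F_T=\frac{K_m}{j!}\,\sin^{(j)}(\bar q)\prod_{i=1}^jg_{n(T_i)}F_{T_i}.
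\]
By Taylor's formula, $F_n=\sum_{n(T)=n}F_T$ solves~\eqref{eq:fast} if the series converges
absolutely. There are at most $C^N$ trees with $N$ vertices.

\begin{lemma}\label{lem:count}
Let $T$ be a tree and $n=n(T)$. For every $x>0$,
\begin{equation}\label{eq:count}
\#\{l:|n_l\cdot\omega|<x\}\le CNx^{1/(d-1)}+N-|n| .
\end{equation}
Moreover,
\begin{equation}\label{eq:product}
w_T\prod_l\max\{|\lambda_l|,h^{-1/d}\}^{-2}\le h^{-2}C^N(\mu h^2)^{|n|}\,h^{2(N-|n|)/d}.
\end{equation}
\end{lemma}

\begin{proof}
Cut all the lines counted in~\eqref{eq:count} and discard the piece containing the root. The number
of remaining pieces equals the number of cut lines. Call a piece \emph{terminal}, \emph{simple} or
\emph{branching} according as zero, one or more cut lines hang from it. The number of branching
pieces does not exceed the number of terminal ones.

The sum $m$ of the modes in a terminal or simple piece satisfies $|m\cdot\omega|<2x$. If $m\ne0$,
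which is always so for a terminal piece, then by (H2) the piece has at least
$(\gamma/2x)^{1/(d-1)}$ vertices. Deleting the pieces with $m=0$ leaves a set of vertices whose
modes add up to $n$. So there are at most $N-|n|$ such pieces, and~\eqref{eq:count} follows.

Put $x_0=h^{1-1/d}$. Integrating~\eqref{eq:count} against $2\,dx/x$ over $[x_0,1]$ gives
\[
\prod_l\max\{|n_l\cdot\omega|,x_0\}^{-2}\le C^Nx_0^{-2(N-|n|)} .
\]
There are $N-1$ lines. At least $|n|$ modes are nonzero, so $w_T\le C^N\mu^{|n|}$ by (H3). This
proves~\eqref{eq:product}.
\end{proof}

\subsection{Estimates}

Each leaf carries the factor $\sin\bar q\in\cX$. All vertex factors have norms at most $\vr^C$, and
$|g_n|\le\Lambda_n^{-2}$. Therefore~\eqref{eq:product} gives
\begin{equation}\label{eq:FT}
\|F_T\|\le h^{-2}\vr^{CN}e^{-\ell|n|}\,h^{2(N-|n|)/d},\qquad n=n(T).
\end{equation}
The part of the force that $W$ does not balance is described by
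$r_n=e^{i\lambda_nu}\chi_nF_n$, $n\ne0$.

\begin{lemma}\label{lem:fast}
The tree series converges absolutely in $\|\cdot\|_*$ and is holomorphic in $b$. We have
\begin{equation}\label{eq:small}
\|F-K\sin\bar q\|_*\le\vr^Ch^2,\qquad\|W\|_*+\|\partial_uW\|_*+\|\sD W\|_*\le\vr^Ch,
\end{equation}
and, for $n\ne0$,
\begin{gather}
\|W_n\|+h^2\bigl(\|F_n\|+\|\partial_uW_n\|+\|(\sD W)_n\|\bigr)\le\vr^{C|n|}e^{-\ell|n|},
\label{eq:modes}\\
\|r_n\|\le e^{-(1-\kappa)E(n)} .\label{eq:rn}
\end{gather}
All of this remains true if some of the multipliers $g_n$ are replaced by zero.
\end{lemma}

\begin{proof}
By~\eqref{eq:FT}, $\|F_T\|\le h^{-2}(\vr^Ch^{2/d})^N$. So the series converges, and the trees with
$N\ge2d$ contribute at most $\vr^Ch^2$. For $N<2d$ all lines have $|\lambda_l|\ge c/h$, and
$\|F_T\|\le\vr^Ch^{2(N-1)}$. The trees with $N=1$ add up to $K\sin\bar q$. This proves the first
bound in~\eqref{eq:small}.

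The symbols $g_n$, $\sigma g_n$ and $(\sigma+\lambda_n)g_n$ are at most $2/(\eta\Lambda_n)$ in
modulus. This number is at most $1$ for all $n\neq0$, and at most $\vr^Ch$ for $n\in\cN$. The second
bound in~\eqref{eq:small} follows.

Summing~\eqref{eq:FT} over $N\ge|n|$ gives~\eqref{eq:modes}; for $W_n$ we also use
$\Lambda_n^{-2}\le\vr^Ch^2|n|^{2d}$. Finally, $\hat r_n(\sigma)=\hat F_n(\sigma-\lambda_n)$ for
$|\sigma|<\Lambda_n$, and $\hat r_n=0$ elsewhere. Hence
$\|r_n\|\le e^{2a\Lambda_n-a|\lambda_n|}\|F_n\|$. The quantities $\Lambda_n$, $\eta|\lambda_n|$,
$|n|\log\vr$ and $\vr$ are all $o(\kappa E(n))$, which gives~\eqref{eq:rn}.
\end{proof}

\section{The slow part: proof of Proposition~\ref{prop:reduction}}\label{sec:slow}

\paragraph{Step 1: the slow equation.} Let $z=(z_n)_{n\ne0}$ range over the open unit ball for the
norm $\sup_n|z_n|/\rho_n$, where $\rho_n=e^{(1-2\kappa)E(n)}$. Consider
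\begin{equation}\label{eq:slow}
\bar q''=F_0+\sum_{n\ne0}z_nr_n+\alpha\psi,\qquad\int b\psi=0,
\end{equation}
where $F_0$ and $r_n$ depend on $b$. This is the equation of Lemma~\ref{lem:green} with
$r=F_0-\sin q^0-b\cos q^0+\sum z_nr_n$. By \eqref{eq:small}, \eqref{eq:rn} and~\eqref{eq:sum},
$\|r\|\le\vr^C(\|b\|^2+h^2)$.

The associated fixed point map is holomorphic and is bounded by $\vr^Ch^2$ for $\|b\|\le2h$. By
Cauchy's inequality it is a contraction of the ball $\|b\|\le h$. We obtain $b$, $\alpha$ and
$Q=\bar q+W$, holomorphic in $z$, with $\|b\|+\|b'\|\le h$.

The equations are invariant under the substitution
\[
Q(u,\theta)\mapsto2\pi-Q(-u,-\theta),\qquad z_n\mapsto z_{-n},\qquad\alpha\mapsto-\alpha,
\]
and under complex conjugation combined with $z_n\mapsto\bar z_{-n}$. By uniqueness the solution has
both symmetries. In particular, for $z=0$ the function $b$ is real and odd, and $\alpha=0$.

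\paragraph{Step 2: the curves $q_\beta$.} Take $z_n=e^{in\cdot\beta}$ and
$q_\beta(t)=Q(t,\beta+\Omega t)$. Since $(\sD^2W)_n=(1-\chi_n)F_n$, equations~\eqref{eq:fast}
and~\eqref{eq:slow} add up to the equation in item~1. The symmetry comes from Step~1. Item~2 follows
from~\eqref{eq:small} and~\eqref{eq:modes}. Indeed, by Cauchy's inequality the dependence of $Q$ on
$\beta$ through $z$ contributes only $O(\sup_n|n|/\rho_n)=O(h^2)$ to $\partial_\beta q_\beta$.

\paragraph{Step 3: the action.} Let
\[
\cL(Q)=\tfrac12(\sD Q)^2+K(1-\cos Q),\qquad\cF(z)=\cM_0\cL(Q)+\sum_{n\ne0}z_n\cM_n\cL(Q).
\]
Then $\cA(\beta)$ is the value of $\cF$ at $z_n=e^{in\cdot\beta}$. With $y=b+W$ we have
\[
1-\cos Q=\tfrac12\psi^2+\sin q^0\sin y+\cos q^0\,(1-\cos y),
\]
so~\eqref{eq:pair} applies to every term of $\cL$. Insert the submultiplicative weight
$e^{(1-\kappa/2)\ell|n|}$ into the norm $\|\cdot\|_*$. By~\eqref{eq:modes}, the weighted norm of $y$
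is at most $1$, and those of $K$ and $\sD Q$ are at most $h^{-C}$. Hence
$|\cM_n\cL|\le e^{-(1-\kappa)E(n)}$ for $n\ne0$, and $|\cF|\le h^{-C}$.

\paragraph{Step 4: the Fourier coefficients.} The Taylor coefficient of a monomial
$z_{n_1}\cdots z_{n_j}$ in $\cF$ is at most $h^{-C}\exp[-(1-2\kappa)\sum_iE(n_i)]$.
By~\eqref{eq:sum}, the sum of $\exp[-\kappa\sum_iE(n_i)]$ over all monomials is at most $2$.

The point $z_n=e^{in\cdot\beta}$ is a limit in norm of points with finitely many nonzero
coordinates, so the Taylor series represents $\cF$ there. Thus $\cA_k$ is the sum of the
coefficients of the monomials with $\sum n_i=k$. For these, $\sum E(n_i)\ge E(k)$, which proves
item~3. \qed

\medskip
From now on $Q=\bar q+W$ denotes the solution for $z=0$. Its residual $R=\sD^2Q-K\sin Q$ has the
modes $R_0=0$ and $R_n=-\chi_nF_n$.

\begin{lemma}\label{lem:linear}
If $k$ is irreducible, then $\cA_k=\cM_k\cL(Q)+O(e^{-E(k)-cE_1})$.
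\end{lemma}

\begin{proof}
A monomial of degree at least two with $\sum n_i=k$ has $\sum E(n_i)\ge E(k)+\frac12E_1$. This is
clear if $n_1=k$, and follows from~\eqref{eq:gap} otherwise. By Step~4, $\cA_k$ equals
$\partial_{z_k}\cF(0)$ up to the stated error. Let $Y$ be the derivative of the solution with
respect to $z_k$ at $z=0$. Then
\[
\partial_{z_k}\cF(0)=\cM_k\cL(Q)-\sum_{n\ne0}\int R_nY_{-n}\,du .
\]
The transform of $R_n$ vanishes outside $\{|\sigma+\lambda_n|<\Lambda_n\}$, while
$\hat Y_{-n}(-\sigma)$ vanishes on this set. So every integral is zero.
\end{proof}

\section{A series for the irreducible harmonics}\label{sec:trees}

Fix an irreducible $k$. Since $\cA_{-k}=\cA_k$, we may assume that $s=\lambda_k>0$. By
Lemma~\ref{lem:arith}, $s\asymp\ell|k|\asymp E_1$. Keep the function $\bar q$, replace $g_{\pm k}$ by
zero in~\eqref{eq:fast}, and mark the resulting objects with $\flat$. Thus
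$Q^\flat=\bar q+W^\flat$, and $F^\flat_k$ is the sum of $F_T$ over the trees with $n(T)=k$ that have
no line of momentum $\pm k$.

\begin{lemma}\label{lem:formula}
$\displaystyle\cA_k=\frac is\int_\RR F^\flat_k\,\bar q'\,e^{isu}\,du+O(e^{-E(k)-cE_1})$.
\end{lemma}

\begin{proof}
Call a term \emph{negligible} if it is $O(e^{-E(k)-cE_1})$.

\emph{Step 1: replacing $Q$ by $Q^\flat$.} Let $Z=Q-Q^\flat$. Then $Z_0=0$, $Z_{\pm k}=W_{\pm k}$,
and $Z_n=g_n(F-F^\flat)_n$ for the other $n$. We have $\|F-F^\flat\|_*\le\vr^C\|Z\|_*$ and
$|g_n|\le\vr^Ch^{2/d}$. Therefore~\eqref{eq:modes} gives
\[
\|Z\|_*+\|\sD Z\|_*\le e^{-\ell|k|+o(E_1)} .
\]
By Taylor's formula, integration by parts and~\eqref{eq:pair},
\[
\cM_k\cL(Q^\flat)-\cM_k\cL(Q)=\sum_{n\ne0}\int R_nZ_{k-n}e^{isu}\,du
+O\bigl(e^{-as-2\ell|k|+o(E_1)}\bigr).
\]
The last term is negligible.

By (H2) and Lemma~\ref{lem:arith} there is $c_1>0$ such that $|\lambda_n|\ge2s$ for
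$0<|n|<c_1|k|$. For these $n$ the integral is at most $2\pi\|r_n\|\,\|Z\|_*$, and $E(n)\ge\pi s$. For
$|n|\ge c_1|k|$ it is at most $2\pi e^{-as}\|F_n\|\,\|Z\|_*$. By~\eqref{eq:rn}
and~\eqref{eq:modes}, both parts of the sum are negligible.

\emph{Step 2: differentiation in $u$.} Let $R^\flat=\sD^2Q^\flat-F^\flat$. Applying $\cM_k$ to
$\partial_u\cL(Q^\flat)$ and integrating by parts, we get
\[
is\,\cM_k\cL(Q^\flat)=\sum_n\int R_n^\flat\;\partial_uQ^\flat_{k-n}\,e^{isu}\,du .
\]
The term with $n=0$ vanishes, because $Q_k^\flat=0$. For $n=\pm k$ we have $R_n^\flat=-F_n^\flat$.
So the term with $n=k$ equals $-\int F_k^\flat\,\bar q'e^{isu}du$. The term with $n=-k$ is at most
$e^{-as-\ell|k|-\ell|2k|+o(E_1)}$, which is negligible.

Every other term equals $-\int r_n^\flat\,\partial_uW^\flat_{k-n}\,e^{i\lambda_{k-n}u}du$. By
\eqref{eq:pair}, \eqref{eq:modes} and~\eqref{eq:rn} it is at most
$\exp[-(1-\kappa)(E(n)+E(k-n))]$. The sum of these bounds is negligible by~\eqref{eq:gap}
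and~\eqref{eq:sum}. It remains to apply Lemma~\ref{lem:linear}.
\end{proof}

\section{Positivity: proof of Proposition~\ref{prop:positive}}\label{sec:positive}

\subsection{The value of a tree}

We measure the distance to the singularity $i\pi/2$ by the variable $\delta$ defined by
$u=i(\frac\pi2-\delta)$. For a vertex $v$ put $V_v=i^{c_v+1}\sin^{(c_v)}(\bar q)$. This is
$i\sin\bar q$ for even $c_v$ and $-\cos\bar q$ for odd $c_v$. Put also $V_0=\bar q'$, where $0$ is an
extra index. For $b=0$ these three functions are
\[
\frac{2\cos\delta}{\sin^2\delta},\qquad\frac2{\sin^2\delta}-1,\qquad\frac2{\sin\delta}.
\]
Since $b$ is real and odd, they are real for real $\delta$. Since $\|b\|+\|b'\|\le h$,
\begin{equation}\label{eq:V}
V_v=2\delta^{-2}+O(1),\qquad V_0=2\delta^{-1}+O(1)\qquad(\eta\le\Re\delta\le1).
\end{equation}

Write $V_v(\delta)=\int e^{-\sigma\delta}\,d\nu_v(\sigma)$, so that
$d\nu_v(\sigma)=e^{\pi\sigma/2}\,d\hat V_v(-\sigma)$. The measure $\nu_0$ has a density. Attach a
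variable $\sigma_v$ to each vertex, put $\sigma_0=s-\sum_v\sigma_v$, and let $\sigma_l$ be the sum of
the $\sigma_v$ over the subtree that hangs from $l$. Let
$d\boldsymbol\nu=2\pi\,\nu_0(\sigma_0)\prod_vd\nu_v(\sigma_v)$.

Since $\sum_v(c_v+1)=2N-1$, the vertices contribute the factor $(-i)^{2N-1}$. The lines contribute
$(-1)^{N-1}$. The product of the two is $-i$ for every tree. Consequently,
\begin{equation}\label{eq:JT}
\frac is\int F_T\,\bar q'e^{isu}\,du=\frac{e^{-\pi s/2}}s\,w_TJ_T,\qquad
J_T=\int\prod_l\frac{\mathbf 1_{\{|\lambda_l-\sigma_l|\ge\Lambda_{n_l}\}}}{(\lambda_l-\sigma_l)^2}
\;d\boldsymbol\nu .
\end{equation}
The measure $\boldsymbol\nu$ is real, but it is not positive.

Call a tree of the sum $F_k^\flat$ \emph{short} if $N\le(1+\kappa)|k|$. For a short tree put
\[
\delta_1=\frac{2N}s\asymp\frac1\vr,\qquad B_N=e^{2N}\bigl(2\delta_1^{-2}\bigr)^N .
\]
Note that $N\ge|k|$ exceeds a positive power of $1/h$, and that $s\asymp N\vr$.

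\subsection{A real saddle point}

For real numbers $\tau_v$ with $|\tau_v|\le\delta_1/4$ define
\begin{equation}\label{eq:I}
I(\tau)=\int e^{\sum_v\sigma_v\tau_v}\,d\boldsymbol\nu
=\int_{\Re\delta=\mathrm{const}}e^{s\delta}\,V_0(\delta)\prod_vV_v(\delta-\tau_v)\;d\Im\delta .
\end{equation}
The equality is Fourier inversion. It holds on every line with $\delta_1/2\le\Re\delta\le2\delta_1$.

\begin{lemma}\label{lem:saddle}
There is a constant $\epsilon\in(0,\frac14)$ with the following property. If $T$ is short and
$\max_v|\tau_v|\le\epsilon'\delta_1$ with $0\le\epsilon'\le\epsilon$, then
$I(\tau)\ge B_N\,e^{-C\epsilon'N-o(N)}>0$.
\end{lemma}

\begin{proof}
Put $\delta=\delta_1\zeta$, so that $s\delta=2N\zeta$. By~\eqref{eq:V}, in the disc
$|\zeta-1|\le\frac12$ we can write
\[
e^{s\delta}\prod_vV_v(\delta-\tau_v)=B_N\,e^{2Nf(\zeta)},\qquad f=\zeta-1-\log\zeta+f_1 .
\]
Here $f_1$ is holomorphic and real on the real axis, and $|f_1|\le C\epsilon'+o(1)$. In the same disc
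$\delta_1V_0=2/\zeta+o(1)$.

For small $\epsilon$ the function $f$ has a real critical point $\zeta_*$, with
$|\zeta_*-1|+|f(\zeta_*)|\le C\epsilon'+o(1)$. Moreover, $\Re f''\ge\frac12$ on the segment
$\zeta_*+iy$, $|y|\le\frac14$. Take the line $\Re\zeta=\zeta_*$ in~\eqref{eq:I}. The functions $f$
are uniformly bounded in the disc, so Laplace's method applies uniformly. The segment contributes
\[
(1+o(1))\,\frac2{\zeta_*}\Bigl(\frac{\pi}{Nf''(\zeta_*)}\Bigr)^{1/2}B_N\,e^{2Nf(\zeta_*)} .
\]

On the rest of the line, \eqref{eq:V} gives $|V_v(\delta-\tau_v)|\le0.96\cdot2\delta_1^{-2}$ if
$\epsilon$ is small, because $(1+\frac1{16})^{-1}<0.95$. Use this for all vertices but one leaf. The
factor of that leaf and $V_0$ have $L^2$ norms at most $\vr^C$ on the line. So the rest contributes
at most $\vr^CB_N\,0.96^Ne^{C\epsilon N+o(N)}$. For small $\epsilon$ this is exponentially smaller
than the contribution of the segment. Since $I(\tau)$ is real, the lemma follows.
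\end{proof}

\subsection{The sign of a short tree}

\begin{lemma}\label{lem:tree}
Uniformly over short trees, $J_T>0$ and $J_T=e^{o(N)}B_N\prod_l\lambda_l^{-2}$.
\end{lemma}

\begin{proof}
\emph{Step 1: the frequencies of the lines.} The momentum $n$ of a line differs from $0$ and $k$, and
$|n|+|k-n|\le N\le(1+\kappa)|k|$. By~\eqref{eq:gap},
\[
\pi\operatorname{dist}\bigl(\lambda_n,[0,s]\bigr)=\tfrac\pi2\bigl(|\lambda_n|+|s-\lambda_n|-s\bigr)
\ge\tfrac12E_1-\kappa\ell|k| .
\]
Hence there is $c_0\in(0,1)$ such that
\begin{equation}\label{eq:away}
\operatorname{dist}\bigl(\lambda_l,[0,s]\bigr)\ge4c_0s\qquad\text{for every line }l .
\end{equation}
Apply~\eqref{eq:count} with $x=\vr hs=o(1)$. It shows that all but $o(N)$ lines have
$|\lambda_l|\ge\vr s$. Together with~\eqref{eq:away} this gives
\begin{equation}\label{eq:Sigma}
\sum_l\frac s{|\lambda_l|}=o(N).
\end{equation}

\emph{Step 2: negative frequencies.} Write $\sigma^-=\max\{-\sigma,0\}$ and
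$U=\sigma_0^-+\sum_v\sigma_v^-$. For $b=0$, formulas~\eqref{eq:transforms} show that $|\nu_v|$ has
the density $2\max\{\sigma,0\}+O(e^{-3|\sigma|})$, apart from a possible unit mass at zero. The terms
due to $b$ have norm at most $\vr^Ch$ in $\cX$, and $\delta_1\ge\eta$. Therefore
\[
\int e^{-\delta_1\sigma+\sigma^-}|d\nu_v|\le2\delta_1^{-2}+C,\qquad
e^{-\delta_1\sigma+\sigma^-}|\nu_0(\sigma)|\le C .
\]
The variables $\sigma_0$ and $\sigma_v$ add up to $s$, and $s\delta_1=2N$. Multiplying these bounds,
we get
\begin{equation}\label{eq:mass}
\int e^{U}\,|d\boldsymbol\nu|\le B_N\,e^{o(N)} .
\end{equation}

Put $\tilde J=J_T\prod_l\lambda_l^2$ and $\Gamma=\{U\le c_0s\}$. The integrand of $\tilde J$ is at
most $\eta^{-2N}$. So the complement of $\Gamma$ contributes at most
$\eta^{-2N}e^{-c_0s}B_Ne^{o(N)}\le B_Ne^{-N}$.

On $\Gamma$ we have $-c_0s\le\sigma_l\le(1+c_0)s$. By~\eqref{eq:away}, the number
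$\lambda_l-\sigma_l$ then has the sign of $\lambda_l$, and
\begin{equation}\label{eq:ratio}
0<\frac{|\lambda_l|}{|\lambda_l-\sigma_l|-c_0s}\le1+\frac{Cs}{|\lambda_l|}\le C .
\end{equation}
Also $\Lambda_{n_l}=\eta|\lambda_l|$, since $4c_0s\ge h^{-1/d}$. Thus all indicators
in~\eqref{eq:JT} equal one on $\Gamma$, and
\[
\tilde J=\int_\Gamma\prod_l\Bigl(1-\frac{\sigma_l}{\lambda_l}\Bigr)^{-2}d\boldsymbol\nu+O(B_Ne^{-N}).
\]
By \eqref{eq:Sigma}--\eqref{eq:ratio}, $|\tilde J|\le B_Ne^{o(N)}$.

\emph{Step 3: divisors as shifts.} Let $\xi_l$ be independent random variables with the density
$\xi e^{-\xi}$ on $(0,\infty)$. Then $\EE e^{x\xi_l}=(1-x)^{-2}$ for $x<1$. Let $\tau_v$ be the sum
of $\xi_l/\lambda_l$ over the lines between $v$ and the root. On $\Gamma$,
\[
\prod_l\Bigl(1-\frac{\sigma_l}{\lambda_l}\Bigr)^{-2}=\EE\,e^{\sum_l\sigma_l\xi_l/\lambda_l}
=\EE\,e^{\sum_v\sigma_v\tau_v}.
\]
Put $\Theta=\sum_l\xi_l/|\lambda_l|$, so that $\max_v|\tau_v|\le\Theta$. By Chebyshev's inequality,
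\eqref{eq:ratio} and~\eqref{eq:Sigma}, on $\Gamma$ we have
\[
\EE\bigl[\mathbf 1_{\{\Theta>\epsilon\delta_1\}}e^{\sum\sigma_v\tau_v}\bigr]
\le e^{-c_0s\epsilon\delta_1}\prod_l\Bigl(1-\frac{\sigma_l}{\lambda_l}-\frac{c_0s}{|\lambda_l|}\Bigr)^{-2}
\le e^{-2c_0\epsilon N+o(N)} .
\]
If $\Theta\le\epsilon\delta_1$, then outside $\Gamma$
\[
e^{\sum\sigma_v\tau_v}\le e^{\delta_1(s+2U)}\le e^{2N-c_0s/2}\,e^{U} .
\]
By~\eqref{eq:mass}, we may first discard the event $\Theta>\epsilon\delta_1$ and then extend the
integral from $\Gamma$ to the whole space. The result is
\[
\tilde J=\EE\bigl[\mathbf 1_{\{\Theta\le\epsilon\delta_1\}}\,I(\tau)\bigr]+O(B_Ne^{-c_0\epsilon N}).
\]

\emph{Step 4: conclusion.} By Lemma~\ref{lem:saddle} the quantity under the expectation is
nonnegative. By~\eqref{eq:Sigma}, $\EE\Theta=o(\delta_1)$. With probability at least $\frac12$ we
have $\Theta\le2\EE\Theta$, and then Lemma~\ref{lem:saddle} applies with $\epsilon'=o(1)$. Hence
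$\tilde J\ge B_Ne^{-o(N)}$.
\end{proof}

\subsection{Summation over the trees}

We insert the tree series into Lemma~\ref{lem:formula}. By~\eqref{eq:pair} and~\eqref{eq:FT}, the
trees that are not short contribute at most
\[
h^{-C}e^{-as-\ell|k|}\,\vr^{C|k|}\sum_{j>\kappa|k|}\bigl(\vr^Ch^{2/d}\bigr)^j
\le e^{-E(k)-|k|\sqrt\vr}.
\]

The short trees contribute positive terms by Lemma~\ref{lem:tree}. For them
$|\lambda_l|\ge h^{-1/d}$ and $B_N=\vr^{2N}e^{O(N)}$. Recall that $\mu h^2\vr^2=e^{-\ell}$.
By~\eqref{eq:product} and~\eqref{eq:JT}, their sum is at most
\[
h^{-2}e^{-E(k)}\,C^{|k|}\sum_{j\ge0}\bigl(C\vr^2h^{2/d}\bigr)^j\le e^{-E(k)+C|k|}.
\]

For the lower bound one tree is enough. Write $k=m_1+\dots+m_N$ with $N=|k|$ and $m_i\in\cN$. Since
$|k\cdot\omega|\le1$, the terms can be ordered so that all partial sums $n_j$ satisfy
$|n_j\cdot\omega|\le C$. To do so, choose at each step, whenever possible, a term $m$ for which
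$m\cdot\omega$ and $n_j\cdot\omega$ have opposite signs. Since $|n_j|=j$, no partial sum with
$0<j<N$ equals $0$ or $\pm k$. The chain with these modes is therefore a short tree. It has
$w_T\ge(c\mu)^N$ and $\prod_l\lambda_l^{-2}\ge(ch^2)^{N-1}$, so it contributes at least
$e^{-E(k)-C|k|}$.

Both $|k|\sqrt\vr$ and $E_1$ are much larger than $|k|$. Hence the remaining trees and the error in
Lemma~\ref{lem:formula} change neither the sign nor the estimate. Proposition~\ref{prop:positive} is
proved, and with it Theorems~\ref{thm:size}--\ref{thm:golden}. \qed

\section{Discussion}\label{sec:discussion}

\subsection{The role of the assumptions}

The signs of the coefficients $M_m$ enter only in the summation over the trees. For an even
trigonometric polynomial with coefficients of any sign, Proposition~\ref{prop:reduction} remains
true, with $|w_T|$ in place of $w_T$ in Lemma~\ref{lem:count}. It gives the upper bound
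$\max|\cS|\le e^{-(1-o(1))E_1}$.

The counting of small divisors would work with any Diophantine exponent. We use the exponent $d-1$
in Lemma~\ref{lem:arith}, which puts the saddle point $\delta_1$ close to the singularity of the
separatrix. Closer resonances can move it away, and then~\eqref{eq:V} no longer fixes the sign.

\subsection{Open questions}

\begin{enumerate}
\item \emph{The prefactor.} We determine $\cA_k$ up to a factor $e^{O(|k|)}$. An asymptotic
equivalent would require the growth rate of the sum of the products of small divisors over the
short trees.
\item \emph{Coefficients of both signs.} Is the upper bound above attained for a generic
trigonometric polynomial and most values of $h$?
\item \emph{Other frequencies.} Do the theorems hold for almost every $\omega$?
\item \emph{Rotators.} In the example studied in~\cite{SV01} one of the angles responds to the
pendulum, and some trees acquire a negative sign. Our proof does not cover that case.
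\end{enumerate}

\end{document}
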